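# The Galois correspondence for strictly outer actions of locally compact groups and quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Boutonnet and Brothier: for a strictly outer action of any locally compact group $G$ on any factor $M$, every von Neumann algebra between $M$ and $M\rtimes G$ is $M\rtimes H$ for a closed subgroup $H$. More generally, for strictly outer actions of arbitrary locally compact quantum groups, intermediate subfactors correspond bijectively to coideals. We also extend Suzuki's theorem on intermediate extensions from discrete to locally compact groups. The proof uses Suzuki's method of averaging with coefficients in the small algebra, in a form that needs neither positivity nor norm bounds.

## 1. Introduction

An action of a locally compact group $G$ on a factor $M$ is *strictly outer* if $M'\cap(M\rtimes G)=\mathbb C$. Boutonnet and Brothier [BB] conjectured that every von Neumann algebra between $M$ and $M\rtimes G$ is then the crossed product by a closed subgroup.

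### Previous results

- **Discrete groups.** The statement is due to Izumi, Longo and Popa [ILP]. Choda [Ch] had treated subfactors with a normal conditional expectation.
- **Compact groups.** It follows from [ILP] and [Va1], as explained in [BB].
- **Totally disconnected groups.** It was proved for semifinite $M$ in [BB] and for $\sigma$-finite $M$ by Isono [Is], under a further outerness hypothesis. Nishihara [Ni] showed, in the separable setting, that strict outerness implies this hypothesis.
- **Abelian groups acting on II$_1$ factors.** Houdayer and Marrakchi [HM, Theorem 5.26] proved it when the action has trivial bicentralizer. Their solution of the bicentralizer problem for flows then covers $G=\mathbb R$.
- **Quantum groups.** A correspondence with coideals is known for minimal actions of compact Kac algebras [ILP] and of compact quantum groups (Tomatsu [To]).

To my knowledge the conjecture was open for groups such as $\mathrm{SL}_2(\mathbb R)$ or the Heisenberg group, even on the hyperfinite II$_1$ factor.

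### New results

Theorems A and B make no assumption of separability, amenability or type.

**Theorem A.** *Let a locally compact group $G$ act strictly outerly on a factor $M$. Then $H\mapsto M\rtimes H$ is a lattice isomorphism from the closed subgroups of $G$ onto the von Neumann algebras between $M$ and $M\rtimes G$.*

For an action of a locally compact quantum group $\mathbb G$, the crossed product $N$ is generated by $M$ and a copy of $L=L^\infty(\widehat{\mathbb G})$. The dual action $\beta:N\to L\bar\otimes N$ restricts to a comultiplication $\Gamma$ on $L$. A *coideal* is a von Neumann subalgebra $C\subset L$ with $\Gamma(C)\subset C\bar\otimes L$.

**Theorem B.** *Let a locally compact quantum group act on a factor $M$, with crossed product $N$, and assume $M'\cap N=\mathbb C$. Then*
$$C\mapsto M\vee C,\qquad P\mapsto P\cap L$$
*are mutually inverse lattice isomorphisms between the coideals of $L$ and the von Neumann algebras $M\subset P\subset N$. Moreover,*
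$$M\vee C=\{x\in N:\beta(x)\in C\bar\otimes N\}.$$

Call an action of $G$ on a von Neumann algebra $M_0$ *free* if $M_0'\cap(M_0\rtimes G)\subset M_0$. For factors this is strict outerness. For a second countable group acting on a standard measure space it is essential freeness [Sa].

**Theorem C.** *Let $G$ be a locally compact group and $M_0\subset M$ an inclusion of $G$-von Neumann algebras, the action on $M_0$ being free. Assume one of the following:*

*(a) $M=M_0\bar\otimes D$ with a diagonal action, and $D$ is $\sigma$-finite;*

*(b) $M_0$ is central in $M$, and $M$ is $\sigma$-finite.*

*Then every von Neumann algebra $M_0\subset P\subset M\rtimes G$ satisfies $\beta(P)\subset L(G)\bar\otimes P$. Consequently, $Q\mapsto Q\rtimes G$ is a lattice isomorphism from the $G$-invariant von Neumann algebras between $M_0$ and $M$ onto the von Neumann algebras between $M_0\rtimes G$ and $M\rtimes G$.*

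For countable $G$ and commutative $M$, the last assertion is Suzuki's theorem [Su].

### The method

Suzuki's argument for discrete groups runs as follows. By freeness, the canonical conditional expectation is a limit of maps $x\mapsto\sum p_ixp_i$ with coefficients in the small algebra. It therefore preserves every intermediate algebra.

For non-discrete groups we replace the expectation by Fourier multipliers. Freeness shows that, as operators on $L^2$, these are limits of maps $\Phi(x)=\sum a_ixb_i$ with coefficients in the small algebra. However, we have no bound on the norms of the approximants as maps on the crossed product, and an intermediate algebra $P$ may contain no nonzero square-integrable element.

We get around this by working with the commutant. If $x\in P$, $t\in P'$ and $t_g=u_gtu_g^*$, then
$$t_g\,\Phi(u_gxu_h^*)=\Phi(u_gxu_h^*)\,t_h \qquad (g,h\in G).$$
Integrate against test functions in $g$ and $h$. On the left, the integration in $h$ makes the argument of $\Phi$ square-integrable. On the right, the integration in $g$ does the same for its adjoint. The identity thus depends only on the $L^2$-operators of $\Phi$ and of $z\mapsto\Phi(z^*)^*$, and modular theory lets us pass to the limit in both at once.

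Section 3 carries this out. The group case needs only Sections 2–5.

## 2. Conventions and quoted results

Subalgebras are unital, and we use leg numbering. For a normal functional $\mu$, put $\bar\mu(f)=\overline{\mu(f^*)}$. We use freely that, for von Neumann algebras $P\subset P_1$ and $Q$, an element of $P_1\bar\otimes Q$ lies in $P\bar\otimes Q$ if and only if all its slices by $Q_*$ lie in $P$.

Let $\mathbb G$ be a locally compact quantum group. Let $A=L^\infty(\mathbb G)$ and $L=L^\infty(\widehat{\mathbb G})$ act on $\mathfrak h=L^2(\mathbb G)$. Facts (F1) and (F2) are standard; see [KV]. Facts (F3)–(F5) are from [Va1, Sections 2 and 3]. For groups, (F4) is due to Haagerup [Ha].

**(F1)** The multiplicative unitary $W\in A\bar\otimes L$ gives the comultiplications
$$\Delta(f)=W^*(1\otimes f)W\quad(f\in A),\qquad \Gamma(y)=W(y\otimes1)W^*\quad(y\in L).$$
Here $\Gamma$ is the opposite of the dual comultiplication $\hat\Delta$ of [KV], and $(\mathrm{id}\otimes\Gamma)(W)=W_{12}W_{13}$. The slices $(\mathrm{id}\otimes\nu)(W)$, $\nu\in L_*$, are $\sigma$-weakly dense in $A$, and $A\cap L=\mathbb C$. The flipped right regular representation of $\widehat{\mathbb G}$ is a unitary $V\in L\bar\otimes A'$ with $\Gamma(y)=V(1\otimes y)V^*$.

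**(F2)** Let $\hat\Lambda:\mathfrak n_{\hat\varphi}\to\mathfrak h$ be the GNS map of the left Haar weight of $(L,\hat\Delta)$. For $y\in\mathfrak n_{\hat\varphi}$ and $\nu\in L_*$, we have $(\mathrm{id}\otimes\nu)\Gamma(y)\in\mathfrak n_{\hat\varphi}$ and
$$\hat\Lambda\big((\mathrm{id}\otimes\nu)\Gamma(y)\big)=(\mathrm{id}\otimes\nu)(W)\,\hat\Lambda(y).$$
The set $I$ of $\mu\in A_*$ for which $y_\mu:=(\mu\otimes\mathrm{id})(W^*)$ lies in $\mathfrak n_{\hat\varphi}$ is dense in $A_*$.

Now let $\alpha:M\to A\bar\otimes M$ be an action on a von Neumann algebra, so that $(\mathrm{id}\otimes\alpha)\alpha=(\Delta\otimes\mathrm{id})\alpha$. Fix a normal semifinite faithful weight $\theta$ on $M$, with GNS space $K$, GNS map $\Lambda_\theta$ and conjugation $J_\theta$.

**(F3)** The crossed product is $N=\alpha(M)\vee(L\otimes1)$, acting on $\mathcal H=\mathfrak h\otimes K$. The dual action is
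$$\beta(x)=W_{12}(\mathrm{id}\otimes\alpha)(x)W_{12}^*=V_{12}(1\otimes x)V_{12}^*. \tag{1}$$
Both formulas can be checked on the generators of $N$.

Unless this concrete picture is needed, we identify $m\in M$ with $\alpha(m)$ and $y\in L$ with $y\otimes1$. Then
$$\beta(m)=1\otimes m,\qquad \beta(y)=\Gamma(y),\qquad (\Gamma\otimes\mathrm{id})\beta=(\mathrm{id}\otimes\beta)\beta,$$
and the fixed point algebra of $\beta$ is $M$. Viewing $W$ in $A\bar\otimes N$, we have
$$W^*(1\otimes m)W=\alpha(m)\in A\bar\otimes M. \tag{2}$$

**(F4)** The dual weight $\psi$ on $N$ has a GNS map $\Lambda:\mathfrak n_\psi\to\mathcal H$ with
$$\Lambda(ym)=\hat\Lambda(y)\otimes\Lambda_\theta(m)\qquad(y\in\mathfrak n_{\hat\varphi},\ m\in\mathfrak n_\theta).$$
These products span a $\sigma$-strong$^*$–norm core for $\Lambda$. The modular group $\sigma$ and conjugation $J$ of $\psi$ satisfy
$$\sigma_s\circ\alpha=\alpha\circ\sigma^\theta_s,\qquad J\alpha(m)J=1\otimes J_\theta mJ_\theta.$$

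**(F5)** For every action,
$$\alpha(M)=\{z\in A\bar\otimes M:(\Delta\otimes\mathrm{id})(z)=(\mathrm{id}\otimes\alpha)(z)\}.$$
Apply this to the action $\hat\Delta|_C$ of $\widehat{\mathbb G}$ on a coideal $C$. It shows that if $y\in L$ and $\Gamma(y)\in C\bar\otimes L$, then $y\in C$.

**The group case.** For a group $G$ we have $A=L^\infty(G)$ and $L=L(G)$. The unitary $W$ is the function $g\mapsto\lambda_g$, and $\alpha(m)$ is the function $g\mapsto\alpha_{g^{-1}}(m)$. Also $\Gamma(\lambda_g)=\lambda_g\otimes\lambda_g$ and $C_c(G)\subset I$. We write $u_g$ for $\lambda_g$ viewed in $N$.

**Modular theory.** Let $\nabla$ be the modular operator of $\psi$, and put $\gamma_s=\operatorname{Ad}\nabla^{is}$ on $B(\mathcal H)$. For $z,n\in\mathfrak n_\psi$ and $\sigma$-entire $b\in N$, we have [Ta]
$$zJ\Lambda(n)=JnJ\Lambda(z),\qquad \Lambda(zb)=J\sigma_{i/2}(b)^*J\Lambda(z). \tag{3}$$

## 3. Averaging without norm bounds

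In this section $M_0\subset M$ is a von Neumann subalgebra such that
$$\alpha(M_0)\subset A\bar\otimes M_0,\qquad \sigma^\theta_s(M_0)=M_0\ \ (s\in\mathbb R),\qquad \theta|_{M_0}\text{ is semifinite}. \tag{4}$$
The choice $M_0=M$ is always allowed.

For a linear map $\Phi:N\to N$, put
$$\Phi^\dagger(z)=\Phi(z^*)^*,\qquad \Phi^s=\sigma_s\circ\Phi\circ\sigma_{-s}.$$
Say that $\Phi$ is *$L^2$-bounded* if it preserves $\mathfrak n_\psi$ and there is $[\Phi]\in B(\mathcal H)$ with $\Lambda(\Phi(z))=[\Phi]\Lambda(z)$ for all $z\in\mathfrak n_\psi$. For normal $\Phi$ it suffices to check this on the core in (F4), because the graph of $\Lambda$ is $\sigma$-weak–weak closed.

Call $\Phi$ *admissible* if it is normal and completely bounded, and both $\Phi$ and $\Phi^\dagger$ are $L^2$-bounded. In that case $\Phi^s$ is admissible, $[\Phi^s]=\gamma_s([\Phi])$, and $(\Phi^s)^\dagger=(\Phi^\dagger)^s$. A set $\mathcal F$ of admissible maps is *stable* if $\Phi^s\in\mathcal F$ for all $\Phi\in\mathcal F$ and $s\in\mathbb R$.

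The first lemma is a variant of the usual core argument for analytic generators; compare [CZ].

**Lemma 3.1.** *Let $\mathcal F$ be stable. Let $\Psi$ be admissible, with $[\Psi]$ in the $\sigma$-weakly closed linear span of $\{[\Phi]:\Phi\in\mathcal F\}$. Let $\omega_1,\omega_2\in B(\mathcal H)_*$. If*
$$\omega_1([\Phi])=\omega_2(J[\Phi^\dagger]J) \tag{5}$$
*holds for all $\Phi\in\mathcal F$, then it holds for $\Psi$.*

*Proof.* For admissible $\Phi$, write $c_\Phi=[\Phi]$ and $d_\Phi=J[\Phi^\dagger]J$. Let $S=J\nabla^{1/2}$. On the core $\Lambda(\mathfrak n_\psi\cap\mathfrak n_\psi^*)$ of $S$ we have $S[\Phi]=[\Phi^\dagger]S$. Hence
$$d_\Phi\nabla^{1/2}\subset\nabla^{1/2}c_\Phi .$$

Let $\xi,\eta$ have compact spectral support for $\log\nabla$. The function
$$F(w)=\langle c_\Phi\nabla^{-iw}\xi,\nabla^{-i\bar w}\eta\rangle$$
is entire and bounded on horizontal strips. For real $s$,
$$F(s)=\langle\gamma_s(c_\Phi)\xi,\eta\rangle,\qquad F(s-i/2)=\langle\gamma_s(d_\Phi)\xi,\eta\rangle .$$
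Put $g_n(w)=\sqrt{n/\pi}\,e^{-nw^2}$. Shifting the contour gives, for every admissible $\Phi$,
$$\int_{\mathbb R} g_n(s)\gamma_s(d_\Phi)\,ds=\int_{\mathbb R} g_n(s+i/2)\gamma_s(c_\Phi)\,ds. \tag{6}$$

Now let $\Phi\in\mathcal F$. Since $J$ commutes with $\nabla^{is}$, equation (5) for $\Phi^s$ reads $\omega_1(\gamma_s(c_\Phi))=\omega_2(\gamma_s(d_\Phi))$. By (6), the identity
$$\int g_n(s)\,\omega_1(\gamma_s(c))\,ds=\int g_n(s+i/2)\,\omega_2(\gamma_s(c))\,ds$$
holds for $c=c_\Phi$. Both sides are normal linear functionals of $c$, so it also holds for $c=c_\Psi$. Applying (6) to $\Psi$, we get
$$\int g_n(s)\,\omega_1(\gamma_s(c_\Psi))\,ds=\int g_n(s)\,\omega_2(\gamma_s(d_\Psi))\,ds .$$
Let $n\to\infty$. ∎

Let $x\in N$, and let $t\in B(\mathcal H)$ commute with $M_0$. Define
$$\tilde t=W(1\otimes t)W^*\in A\bar\otimes B(\mathcal H),\qquad X=W_{13}\,x_3\,W_{23}^*\in A\bar\otimes A\bar\otimes N .$$
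By (2) and (4), $\tilde t$ commutes with $1\otimes M_0$. Also,
$$\tilde t_{13}X-X\tilde t_{23}=W_{13}(tx-xt)_3W_{23}^*. \tag{7}$$

**Definition 3.2.** An admissible map $\Phi$ *preserves* $(x,t)$ if, with $\Phi_3=\mathrm{id}\otimes\mathrm{id}\otimes\Phi$,
$$\tilde t_{13}\,\Phi_3(e_3^*Xf_3)=\Phi_3(e_3^*Xf_3)\,\tilde t_{23}\qquad\text{for all }e,f\in M_0. \tag{8}$$

By (7), the identity map preserves $(x,t)$ if and only if $xt=tx$.

**Proposition 3.3.** *Let $\mathcal F$ and $\Psi$ be as in Lemma 3.1. If every $\Phi\in\mathcal F$ preserves $(x,t)$, then so does $\Psi$.*

*Proof.* We begin with a formula. Let $\Phi$ be admissible, $Y\in A\bar\otimes N$, $z,n\in\mathfrak n_\psi$ and $v\in\mathfrak h$. Then
$$(\mathrm{id}\otimes\Phi)\big(Y(1\otimes z)\big)\,(v\otimes J\Lambda(n))=(1\otimes JnJ[\Phi])\,Y\,(v\otimes\Lambda(z)). \tag{9}$$
Indeed, pair the first leg with $v'\in\mathfrak h$ and put $y=(\omega_{v,v'}\otimes\mathrm{id})(Y)$. The claim becomes $\Phi(yz)J\Lambda(n)=JnJ[\Phi]\,y\Lambda(z)$, which follows from (3).

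By separate normality and (4), it suffices to prove (8) for $\Psi$ when $e,f\in M_0\cap\mathfrak n_\theta$. Fix such $e,f$, and fix $\mu,\nu\in I$. For any admissible $\Phi$, let $S_1(\Phi)$ and $S_2(\Phi)$ be the slices of the left and right sides of (8) by $\bar\mu\otimes\nu\otimes\mathrm{id}$.

Slicing leg 2 first in $S_1$, and leg 1 first in $S_2$, we find
$$S_1(\Phi)=(\bar\mu\otimes\mathrm{id})\Big(\tilde t\;(\mathrm{id}\otimes\Phi)\big((1\otimes e^*)W(1\otimes xy_\nu f)\big)\Big),$$
$$S_2(\Phi)^*=(\bar\nu\otimes\mathrm{id})\Big(\tilde t^{\,*}\,(\mathrm{id}\otimes\Phi^\dagger)\big((1\otimes f^*)W(1\otimes x^*y_\mu e)\big)\Big).$$
By (F4), both $xy_\nu f$ and $x^*y_\mu e$ lie in $\mathfrak n_\psi$.

Fix $\xi=J\Lambda(n)$ and $\xi'=J\Lambda(n')$ with $n,n'\in\mathfrak n_\psi$. Since $A$ is in standard form, we can write $\bar\mu=\omega_{v,v'}$. By (9),
$$\langle S_1(\Phi)\xi,\xi'\rangle=\big\langle\tilde t\,(1\otimes JnJ\,[\Phi]\,e^*)\,W\,(v\otimes\Lambda(xy_\nu f)),\;v'\otimes\xi'\big\rangle .$$
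This is $\omega_1([\Phi])$ for a normal functional $\omega_1$ independent of $\Phi$.

In the same way, $\langle S_2(\Phi)^*\xi',\xi\rangle$ is a fixed normal functional evaluated at $[\Phi^\dagger]$. Taking complex conjugates,
$$\langle S_2(\Phi)\xi,\xi'\rangle=\omega_2(J[\Phi^\dagger]J)$$
for a normal functional $\omega_2$ independent of $\Phi$.

By hypothesis, (5) holds on $\mathcal F$. By Lemma 3.1 it holds for $\Psi$. The vectors $\xi,\xi'$ range over a dense subspace, so $S_1(\Psi)=S_2(\Psi)$. Since $I$ is dense in $A_*$, (8) holds for $\Psi$. ∎

The following corollary is our substitute for Suzuki's averaging.

**Corollary 3.4.** *Suppose $t$ commutes with $M_0$ and with $x\in N$. Then every admissible $\Psi$ with $[\Psi]\in M_0\vee JM_0J$ preserves $(x,t)$.*

*Proof.* Let $\mathcal F$ consist of the maps $z\mapsto azb$, where $a,b\in M_0$ are $\sigma$-entire. By (3) and (4), this is a stable set of admissible maps. Their operators $aJ\sigma_{i/2}(b)^*J$ span a $\sigma$-weakly dense subspace of $M_0\vee JM_0J$. Each of these maps preserves $(x,t)$, by (7) and because $\tilde t$ commutes with $1\otimes M_0$. Apply Proposition 3.3. ∎

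## 4. Consequences of freeness

Put
$$\mathcal M=M\vee JMJ=\alpha(M)\vee(1\otimes J_\theta MJ_\theta).$$
By (F4), $\mathcal M$ and $\mathcal M'$ are invariant under every $\gamma_s$. Part (a) of the next lemma is known (compare [Va1]); we include a proof.

**Lemma 4.1.**

*(a) If $M'\cap N=\mathbb C$, then $\mathcal M'=A'\otimes1$ and $\mathcal M=A\bar\otimes B(K)$.*

*(b) If $\mathbb G$ is a group and $M'\cap N\subset M$, then $A\otimes1\subset\mathcal M$.*

*Proof.* We have $\mathcal M'=\alpha(M)'\cap(B(\mathfrak h)\bar\otimes M)$, which contains $A'\otimes1$. For $z\in\mathcal M'$, set
$$z^\natural=W_{12}(\mathrm{id}\otimes\alpha)(z)W_{12}^*\in B(\mathfrak h)\bar\otimes N .$$
By (1), $z^\natural$ commutes with $1\otimes\alpha(M)$. Thus $z^\natural\in B(\mathfrak h)\bar\otimes(M'\cap N)$.

(a) Here $z^\natural=d\otimes1\otimes1$ for some $d\in B(\mathfrak h)$, so
$$(\mathrm{id}\otimes\alpha)(z)=W^*(d\otimes1)W\otimes1 .$$
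The slices of this element over the first leg lie in $\alpha(M)\cap(L\otimes1)\subset(A\cap L)\otimes1=\mathbb C$. Hence $z=d'\otimes1$, where $(d\otimes1)W=W(d'\otimes1)$. Slicing the second leg gives $df=fd'$ for all $f\in A$. Therefore $d'=d\in A'$.

(b) Both $z^\natural$ and $(\mathrm{id}\otimes\alpha)(z)$ lie in $B(\mathfrak h)\bar\otimes\alpha(M)$. As $A$ is abelian, both commute with $1\otimes A\otimes1$. So $(\mathrm{id}\otimes\alpha)(z)$ commutes with $\Delta(A)\otimes1$ and with $1\otimes A\otimes1$.

The change of variables $(g,h)\mapsto(gh,h)$ shows that $\Delta(A)\vee(1\otimes A)=A\bar\otimes A$. Thus every $z\in\mathcal M'$ commutes with $A\otimes1$. ∎

## 5. Proof of Theorem C

In case (a), take $\theta=\theta_0\otimes\omega$, where $\theta_0$ is a normal semifinite faithful weight on $M_0$ and $\omega$ is a faithful normal state on $D$. In case (b), take $\theta$ to be a faithful normal state. In both cases (4) holds.

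**Step 1: $A\otimes1\subset M_0\vee JM_0J$.** Represent $M_0$ standardly, with conjugation $J_0$. There is a normal unital $*$-homomorphism
$$\varrho:M_0\vee J_0M_0J_0\to B(K),\qquad \varrho(a)=a,\quad\varrho(J_0aJ_0)=J_\theta aJ_\theta .$$
In case (a) it is an amplification. In case (b) it is the given representation of $M_0$, since both conjugations send $a\in M_0$ to $a^*$.

Lemma 4.1(b), applied to $M_0$, gives $A\otimes1\subset\alpha(M_0)\vee(1\otimes J_0M_0J_0)$. Now apply $\mathrm{id}\otimes\varrho$.

**Step 2: invariance.** For $\nu\in L_*$, let $m_\nu=(\nu\otimes\mathrm{id})\beta$ be the Fourier multiplier. Since $\Gamma$ is cocommutative, (F2) and (F4) give
$$[m_\nu]=(\mathrm{id}\otimes\nu)(W)\otimes1\in A\otimes1 .$$
Also $m_\nu^\dagger=m_{\bar\nu}$, so $m_\nu$ is admissible.

Let $M_0\subset P\subset N$, $x\in P$ and $t\in P'$. By Step 1 and Corollary 3.4, every $m_\nu$ preserves $(x,t)$. Take $e=f=1$ in (8), and label by $0$ the leg in $L$ created by $\beta$. Since $\nu$ is arbitrary, we get $\tilde t_{13}Y=Y\tilde t_{23}$, where
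$$Y=(\mathrm{id}\otimes\mathrm{id}\otimes\beta)(X)=W_{10}W_{13}\,\beta(x)_{03}\,W_{23}^*W_{20}^* .$$

As $A$ is abelian, $W_{10}$ and $W_{20}$ commute with $\tilde t_{13}$ and $\tilde t_{23}$, and can be cancelled. What remains is
$$W_{13}\,t_3\,\beta(x)_{03}\,W_{23}^*=W_{13}\,\beta(x)_{03}\,t_3\,W_{23}^* .$$
Thus $\beta(x)$ commutes with $1\otimes P'$. This proves $\beta(P)\subset L\bar\otimes P$.

**Step 3: the correspondence.** Landstad's theorem [La] states that a von Neumann algebra with a coaction $\beta$ of $G$, containing a unitary representation $u$ with $\beta(u_g)=\lambda_g\otimes u_g$, is generated by $u(G)$ and the fixed points of $\beta$.

If $P\supset M_0\rtimes G$, the theorem applies to $P$ by Step 2, and gives $P=(P\cap M)\rtimes G$. Conversely, a $G$-invariant $Q\subset M$ is the fixed point algebra of $\beta$ on $Q\rtimes G$. So $Q\mapsto Q\rtimes G$ and $P\mapsto P\cap M$ are mutually inverse and preserve inclusions. ∎

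Take $M_0=M$ a factor. Intermediate algebras invariant under $\beta$ are then crossed products by closed subgroups [NT, Chapter VII.2], so Theorem C already yields the conjecture. In Section 7 we deduce Theorem A from Theorem B instead.

## 6. Proof of Theorem B

Assume $M'\cap N=\mathbb C$, and take $M_0=M$ in Section 3. For quantum groups, intermediate algebras need not be invariant under $\beta$. We therefore slice the other leg of $\beta$, in the spirit of the tensor splitting theorem of Ge and Kadison [GK].

### 6.1. Slice maps

Let $\rho$ be a normal unital representation of $N$ on a Hilbert space $\mathcal K$. Call $\zeta\in\mathcal K$ *bounded* if there is $R_\zeta\in B(K,\mathcal K)$ with $R_\zeta\Lambda_\theta(m)=\rho(m)\zeta$ for all $m\in\mathfrak n_\theta$.

In the identity representation, the vectors
$$\zeta=J(v\otimes\Lambda_\theta(n)),\qquad v\in\mathfrak h,\ n\in\mathfrak n_\theta, \tag{10}$$
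are total. They are also bounded. Indeed, (F4) and the first formula of (3), applied to $\theta$, give $R_\zeta\eta=J(v\otimes nJ_\theta\eta)$. In particular
$$R_\zeta^*R_\zeta=\|v\|^2J_\theta n^*nJ_\theta. \tag{11}$$

Call $\omega\in N_*$ *tame* if $\omega=\langle\rho(\cdot)\zeta,\zeta'\rangle$ for some $\rho$ and bounded vectors $\zeta,\zeta'$. If $\omega$ is tame, so is $\bar\omega$. By (10), the tame functionals separate the points of $N$.

Using the inclusion $L\subset N$, let $\mathcal F_0$ be the set of maps
$$\Phi(z)=a^*\,(\mathrm{id}\otimes\omega)(\beta(z))\,b,\qquad a,b\in\mathfrak n_\theta,\quad\omega\text{ tame}. \tag{12}$$

**Lemma 6.1.** *Every $\Phi\in\mathcal F_0$ is admissible. The $\sigma$-weakly closed linear span of $\{[\Phi]:\Phi\in\mathcal F_0\}$ is $\mathcal M$.*

*Proof.* The map (12) is normal and completely bounded. The map $\Phi^\dagger$ has the same form, with $(a,b,\omega)$ replaced by $(b,a,\bar\omega)$.

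Write $\omega=\langle\rho(\cdot)\zeta,\zeta'\rangle$. For $y\in\mathfrak n_{\hat\varphi}$ and $m\in\mathfrak n_\theta$,
$$\Phi(ym)=a^*\,(\mathrm{id}\otimes\nu)(\Gamma(y))\,b,\qquad\text{where }\nu=\langle\rho(\cdot)R_\zeta\Lambda_\theta(m),\zeta'\rangle\in L_* .$$
Define $T:\mathcal K\to K$ by $T\xi=\langle\xi,\zeta'\rangle\Lambda_\theta(b)$, and put
$$Y=(1\otimes T)\,(\mathrm{id}\otimes\rho)(W)\,(1\otimes R_\zeta)\in A\bar\otimes B(K).$$
By (F2) and (F4), $\Lambda(\Phi(ym))=\alpha(a)^*Y\Lambda(ym)$. So $\Phi$ is admissible, and $[\Phi]=\alpha(a)^*Y$ lies in $\mathcal M$ by Lemma 4.1(a).

Let $\mathcal V\subset\mathcal M$ be the $\sigma$-weakly closed span of all the operators $Y$. Letting $a$ tend to $1$, we see that it suffices to prove $\mathcal V=\mathcal M$.

Varying $b$ shows that $(1\otimes B(K))\mathcal V\subset\mathcal V$. Next, replace $\rho$ by $(\mathrm{id}\otimes\rho)\beta$, and replace $\zeta,\zeta'$ by $v\otimes\zeta$ and $v'\otimes\zeta'$. These vectors are bounded because $\beta(m)=1\otimes m$. Since $(\mathrm{id}\otimes\Gamma)(W)=W_{12}W_{13}$, the operator $Y$ is replaced by
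$$\big((\mathrm{id}\otimes\omega_{v,v'})(W)\otimes1\big)Y.$$
Thus $(A\otimes1)\mathcal V\subset\mathcal V$. So $\mathcal V$ is a $\sigma$-weakly closed left ideal of $\mathcal M$, and $\mathcal V=\mathcal Mp$ for a projection $p$.

Suppose $p\xi=0$. Take $\rho=\mathrm{id}$ and $\zeta,\zeta'$ as in (10). The vectors $\zeta'$ are total and $W$ is unitary, so $(1\otimes R_\zeta)\xi=0$ for every such $\zeta$. By (11), $(1\otimes J_\theta n^*nJ_\theta)\xi=0$ for all $n\in\mathfrak n_\theta$. Hence $\xi=0$, and $p=1$. ∎

### 6.2. Saturated subalgebras

For a von Neumann subalgebra $E\subset L$, not necessarily a coideal, put
$$N_E=\{x\in N:\beta(x)\in E\bar\otimes N\}.$$
This is a von Neumann algebra containing $M$. Call the algebras of this form *saturated*.

**Lemma 6.2.** *The saturated algebras are exactly the algebras $N\cap\mathcal D'$, where $\mathcal D\subset\mathcal M'$ is a self-adjoint set. In particular, this class is closed under intersections and under every $\sigma_s$.*

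*Proof.* Recall that $\mathcal M'=A'\otimes1$.

We have $x\in N_E$ if and only if $\beta(x)$ commutes with $E'\otimes1$. By the second formula in (1), this holds if and only if $x$ commutes with all the operators
$$(\omega\otimes\mathrm{id})\big(V^*(e\otimes1)V\big)\otimes1,\qquad e\in E',\ \omega\in B(\mathfrak h)_* .$$
These form a self-adjoint subset of $A'\otimes1$.

Conversely, let $\mathcal D=\mathcal D_0\otimes1$ with $\mathcal D_0\subset A'$ self-adjoint. For $d\in\mathcal D_0$, the operator $d\otimes1$ commutes with $W$. By the first formula in (1), $x$ commutes with $d\otimes1$ if and only if $\beta(x)$ commutes with $d\otimes1\otimes1$. Hence $N\cap\mathcal D'=N_E$ with $E=L\cap\mathcal D_0'$.

Closure under intersections is now clear. Finally, $\sigma_s(N\cap\mathcal D')=N\cap\gamma_s(\mathcal D)'$ and $\gamma_s(\mathcal M')=\mathcal M'$. ∎

### 6.3. Every intermediate algebra is saturated

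Let $t=t^*\in B(\mathcal H)$ commute with $M$, and let $s\in\mathbb R$. Put
$$Q(s,t)=\{x\in N:\ \Phi^s\text{ preserves }(x,t)\text{ for all }\Phi\in\mathcal F_0\}.$$

**Lemma 6.3.** $N\cap\{t\}'=\bigcap_{s\in\mathbb R}Q(s,t)$.

*Proof.* The set $\mathcal F=\{\Phi^s:\Phi\in\mathcal F_0,\ s\in\mathbb R\}$ is stable. By Lemma 6.1 and the $\gamma$-invariance of $\mathcal M$, its operators lie in $\mathcal M$ and their closed span contains $1$.

Corollary 3.4 gives the inclusion $\subset$. Proposition 3.3, with $\Psi=\mathrm{id}$, gives the inclusion $\supset$. ∎

**Lemma 6.4.** *Each $Q(s,t)$ is saturated, and $Q(0,t)=N_{L\cap\{t\}'}$.*

*Proof.* Using $L\subset N$, define the normal $*$-homomorphism
$$\pi_s=(\sigma_s\otimes\mathrm{id})\circ\beta\circ\sigma_{-s}:N\to N\bar\otimes N .$$
Then $\pi_s(M)=1\otimes M$. For $\Phi$ as in (12),
$$\Phi^s(z)=\sigma_s(a)^*\,(\mathrm{id}\otimes\omega)(\pi_s(z))\,\sigma_s(b).$$

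We claim that $x\in Q(s,t)$ if and only if
$$\tilde t_{13}\,(\mathrm{id}\otimes\mathrm{id}\otimes\pi_s)(X)=(\mathrm{id}\otimes\mathrm{id}\otimes\pi_s)(X)\,\tilde t_{23}. \tag{13}$$
Suppose (13) holds. We may multiply it on either side by elements of $M$ in leg 4, slice leg 4, and then multiply by elements of $M$ in leg 3, which commute with $\tilde t$. This gives (8) for $\Phi^s$. For the converse, take $e=f=1$ in (8), and use that $\mathfrak n_\theta$ is dense in $M$ and that tame functionals separate $N$.

Now put
$$U=(\mathrm{id}\otimes\pi_s)(W),\qquad Z=U^*(\tilde t\otimes1)U\in A\bar\otimes B(\mathcal H)\bar\otimes N .$$
Since $(\mathrm{id}\otimes\mathrm{id}\otimes\pi_s)(X)=U_{134}\,\pi_s(x)_{34}\,U_{234}^*$, equation (13) is equivalent to
$$Z_{134}\,\pi_s(x)_{34}=\pi_s(x)_{34}\,Z_{234}. \tag{14}$$

By Lemma 6.3, (14) holds for every $x\in M$. Taking $x=1$ gives $Z_{134}=Z_{234}$. So $Z=1\otimes z$ for some self-adjoint $z\in B(\mathcal H)\bar\otimes N$. Taking arbitrary $x\in M$ shows that $z$ commutes with $1\otimes M$. As $M'\cap N=\mathbb C$, we get $z=t_s\otimes1$ for a self-adjoint $t_s\in B(\mathcal H)$.

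Thus (14) says exactly that $\pi_s(x)$ commutes with $t_s\otimes1$. In other words,
$$Q(s,t)=\sigma_s(N_{E_s}),\qquad E_s=\{y\in L:\sigma_s(y)t_s=t_s\sigma_s(y)\}.$$
This algebra is saturated by Lemma 6.2.

For $s=0$ we have $U=W_{12}W_{13}$, so $Z=1\otimes t\otimes1$ and $t_0=t$. ∎

### 6.4. End of the proof

Let $M\subset P\subset N$ and put $C=P\cap L$. By the bicommutant theorem and Lemma 6.3,
$$P=\bigcap_{t=t^*\in P'}\ \bigcap_{s\in\mathbb R}Q(s,t).$$
By Lemmas 6.4 and 6.2, $P=N_E$ for some von Neumann algebra $E\subset L$.

The terms with $s=0$ show that, for $x\in P$, every slice $(\mathrm{id}\otimes\omega)\beta(x)$ commutes with $P'$ and so lies in $C$. Thus $P\subset N_C$. In particular $\Gamma(C)\subset C\bar\otimes L$, so $C$ is a coideal.

Since $C\subset N_E$, we also have $\Gamma(C)\subset E\bar\otimes L$. Therefore, for $x\in N_C$,
$$(\mathrm{id}\otimes\beta)\beta(x)=(\Gamma\otimes\mathrm{id})\beta(x)\in E\bar\otimes L\bar\otimes N .$$
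As $\mathrm{id}\otimes\beta$ is an injective $*$-homomorphism, $\beta(x)$ commutes with $E'\otimes1$. Hence $x\in N_E=P$. We have proved
$$P=N_{P\cap L}\qquad\text{for every intermediate }P. \tag{15}$$

Now let $C$ be any coideal. Clearly $M\vee C\subset N_C$. Applying (15) to $M\vee C$ gives
$$N_C\subset N_{(M\vee C)\cap L}=M\vee C .$$
Hence $M\vee C=N_C$. By (F5),
$$(M\vee C)\cap L=\{y\in L:\Gamma(y)\in C\bar\otimes L\}=C.$$
Equation (15) now reads $P=M\vee(P\cap L)$. So the two maps of Theorem B are mutually inverse, and both preserve inclusions. ∎

## 7. Theorem A and further consequences

*Proof of Theorem A.* By Takesaki and Tatsuuma [TT], $H\mapsto\lambda(H)''$ is an order isomorphism from the closed subgroups of $G$ onto the coideals of $L(G)$. Since $M\vee\lambda(H)''=M\rtimes H$, Theorem B gives the result. ∎

The first corollary extends the Galois correspondence of [ILP] for fixed point algebras beyond compact groups. An action is *integrable* if the elements $m\geq0$ for which $\int_G\alpha_g(m)\,dg$ is bounded span a $\sigma$-weakly dense subspace.

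**Corollary 7.1.** *For an integrable strictly outer action of a locally compact group $G$ on a factor $M$, the map $H\mapsto M^H$ is a lattice anti-isomorphism from the closed subgroups of $G$ onto the von Neumann algebras between $M^G$ and $M$.*

*Proof.* Let $U_g$ be the canonical implementation of the action on $K$. By [Va1, Theorem 5.3], integrability gives a normal surjective $*$-homomorphism
$$M\rtimes G\to J_\theta(M^G)'J_\theta,\qquad m\mapsto m,\quad u_g\mapsto U_g .$$
It is injective because $M\rtimes G$ is a factor.

The map $P\mapsto J_\theta P'J_\theta$ is an anti-isomorphism between the intermediate algebras of $M\subset J_\theta(M^G)'J_\theta$ and those of $M^G\subset M$. Since $U_g$ commutes with $J_\theta$, it sends $M\vee U(H)''$ to $M\cap U(H)'=M^H$. Apply Theorem A. ∎

**Corollary 7.2.** *Let $M$ be a factor of type III$_1$ with separable predual, and $\varphi$ a faithful normal state. The von Neumann algebras strictly between $M$ and its continuous core $M\rtimes_{\sigma^\varphi}\mathbb R$ are exactly the algebras $M\rtimes_{\sigma^\varphi}T\mathbb Z$, $T>0$.*

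*Proof.* The modular flow is strictly outer by the Connes–Takesaki relative commutant theorem [CT]. Apply Theorem A. ∎

This proof does not use the solution of the bicentralizer problem.

Boutonnet and Brothier also asked whether, for strictly outer quantum group actions, all intermediate algebras are invariant under the dual action. Such actions exist for every locally compact quantum group [Va2]. Theorem B determines exactly when the answer is positive.

**Corollary 7.3.** *In the setting of Theorem B, $P=M\vee C$ satisfies $\beta(P)\subset L\bar\otimes P$ if and only if $\Gamma(C)\subset L\bar\otimes C$. Hence all intermediate algebras are invariant if and only if every coideal of $L$ is two-sided.*

*Proof.* If $P$ is invariant, then $\Gamma(C)\subset L\bar\otimes(P\cap L)=L\bar\otimes C$. The converse is checked on the generators $M$ and $C$. ∎

The condition holds for all groups. It fails for $L=\ell^\infty(S_3)$, where a non-normal subgroup gives a coideal that is not two-sided.
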